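# Deformations of normal surface singularities without vanishing cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the deformations of normal complex surface singularities whose general fibre, allowed to be singular, is rationally acyclic. Such a deformation either preserves the resolution graph, or is a rational homology disk smoothing, or leaves a single rational double point of type $A$. In the last case the special fibre is a cyclic $T$-singularity or belongs to one of three infinite families of weighted homogeneous rational singularities. All these cases occur. The three families are constructed from a nodal plane cubic.

## 1. Introduction

Let $(X,0)$ be a normal complex surface singularity and $f:(\mathcal X,0)\to(\mathbb C,0)$ a flat deformation. Its *Milnor fibre* $M$ is the part of a nearby fibre lying in a Milnor ball. It is normal, has finitely many singular points, and is bounded by the link $L$ of $X$.

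**Definition 1.1.** The deformation has *no vanishing cycles* if $\tilde H_*(M;\mathbb Q)=0$. It *preserves the graph* if $M$ has exactly one singular point, with the same weighted minimal good resolution graph as $X$.

Two old problems are special cases of the classification of deformations with no vanishing cycles.

If $M$ is smooth, one has a rational homology disk ($\mathbb Q$HD) smoothing. The weighted homogeneous singularities admitting one were determined by Stipsicz–Szabó–Wahl [SSW] and Bhupal–Stipsicz [BS], and their smoothings by Fowler and Wahl [W3]. Wahl's conjecture that there are no others was recently proved by Beke–Park–Shin–Stipsicz [BPSS] and Park–Shin [PS].

If $X$ is a hypersurface, one has the $\mu$-constant problem in the dimension left out by Lê and Ramanujam. Topological triviality in that case is the subject of the recent preprint [OA].

There are examples of neither kind. Let $\mu_n$ act on $\mathbb C^3$ with weights $(1,-1,a)$, where $(a,n)=1$. The quotient of $xy=(z^n-\tau)^d$ deforms the $T$-singularity $\frac1{dn^2}(1,dna-1)$ of [KSB] to $A_{d-1}$, with no vanishing cycles. We find all remaining examples, with no hypothesis on $X$ or on the singularities of $M$.

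Write $[b_1,\dots,b_k]$ for an arm of rational curves of self-intersections $-b_i$, read outward from the central curve, and $2^p$ for $p$ twos. For $p\ge0$, let $\mathcal T(a_1,a_2,a_3;p)$ be the weighted homogeneous singularity with a rational central $-2$ curve and arms
$$[a_1],\qquad[a_2],\qquad[2^p,\;p+a_3].$$

**Main Theorem.** *If a deformation of a normal surface singularity $X$ has no vanishing cycles, then one of the following holds.*

1. *It preserves the graph.*
2. *It is a $\mathbb Q$HD smoothing.*
3. *$X=\frac1{dn^2}(1,dna-1)$ with $d,n\ge2$ and $(a,n)=1$, and $M$ has one singular point, of type $A_{d-1}$.*
4. *$X=\mathcal T(3,3,3;p)$, and $M$ has one singular point, of type $A_2$.*
5. *$X=\mathcal T(2,4,4;p)$ or $\mathcal T(4,4,2;p)$, and $M$ has one singular point, of type $A_1$.*

*Every singularity in (3)–(5) has such a deformation.*

The singularities in (2) are listed in [BPSS], so the classification is complete.

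**Corollary 1.2.** *Suppose $f$ has no vanishing cycles. Then $M$ has at most one singular point. The graph is preserved if $X$ is Gorenstein, or non-rational, or not weighted homogeneous. It is also preserved if $M$ has a singular point not of type $A$, or if $M$ is acyclic over $\mathbb Z$.*

For $p=0$ the singularities in (4) and (5) are log canonical, and their smoothability is known (see [Pr]). For $p>0$ they are not log canonical. Their general fibres compactify to log del Pezzo surfaces with four singular points, a class studied in [BH].

We use the following result, formerly Wahl's Rational Conjecture.

**Theorem 1.3** ([BPSS], [PS]). *Let $(V,E)$ be the minimal resolution of a rational singularity which is not a rational double point (RDP). Then*
$$h^1(\Theta_V(-\log E))\le h^1(\mathcal O_V(-K-E)),$$
*with equality exactly when the singularity is weighted homogeneous.*

Section 2 treats fibres with only quotient singularities. It extends the dimension count of [BPSS] and [PS] to singular fibres, using Heegaard Floer correction terms. Section 3 restricts the graph of $X$ by converting it into one of the trees classified in [SSW]. Section 4 finishes this case by locating $-1$ curves and blowing down, in the manner of [BS] and [W3].

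Section 5 treats all other fibres, using semistable minimal models and the Miyaoka–Yau inequality. For earlier uses of these tools in deformation theory see [KSB], [W2] and [Ok]. No novelty is claimed for hypersurfaces.

**Conventions.** The semi-universal deformation of $X$ is algebraic (Elkik). Its base can be stratified so that the topology of the fibre and the graphs of its singularities are locally constant on strata. Replacing the classifying arc of $f$ by an algebraic arc in the same local stratum, we may assume $f$ algebraic. We may also make finite base changes.

For a surface $U$ with quotient singularities and local groups $G_x$, put
$$\operatorname{eu}(U)=\chi_{\rm top}(U)-\sum_x(1-1/|G_x|).$$
We need three facts about projective surfaces $Z$ with quotient singularities.

* **(MY)** If $(Z,B)$ is log canonical, $B$ is reduced and $K+B$ is nef, then $(K+B)^2\le3\operatorname{eu}(Z-B)$ [Me].
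* **(KM)** If $-K_Z$ is nef, then $\operatorname{eu}(Z)\ge0$ [KeM, 9.2].
* **(B)** If $-K_Z$ is ample and the Picard number is one, then $Z$ has at most four singular points [Be].

## 2. Fibres with quotient singularities

Consider a rational singularity with minimal resolution $(V,E)$, where $E=E_1+\dots+E_s$ and $E_i^2=-b_i$. Put
$$\sigma=K^2+s,\qquad\iota=\sum(b_i-3).$$
For a rational cycle $l$ put $\varphi(l)=-l\cdot(l+K)/2$. Then
$$(K+2l)^2+s=\sigma-8\varphi(l),\qquad\varphi(K+E)=1-\sigma-\iota.\tag{2.1}$$
For an RDP, $\sigma+\iota=0$. Let $\Lambda$ be the lattice of integral cycles, and $\varphi_{\min}$ the minimum of $\varphi$ on the coset $K+E+\Lambda$.

**Lemma 2.1.** *One has $h^1(\mathcal O_V(-K-E))\le1-\sigma-\iota-\varphi_{\min}$. For an RDP, $\varphi_{\min}=-\sigma-\iota$. For any other quotient singularity, $\varphi_{\min}=1-\sigma-\iota$.*

*Proof.* Let $l$ lie in the coset. If $l\cdot E_i>0$, then replacing $l$ by $l+E_i$ lowers both $h^1(\mathcal O(-l))$ and $\varphi(l)$ by $l\cdot E_i-1$. This process (Laufer's algorithm) ends at the least anti-nef cycle $l'\ge l$ of the coset. By Lipman's vanishing theorem, $h^1(\mathcal O(-l'))=0$. Hence
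$$h^1(\mathcal O(-l))=\varphi(l)-\varphi(l'),$$
which gives the inequality. For an RDP the coset is $\Lambda$ and $\varphi_{\min}=0$.

Now take another quotient singularity, and $l=K+E$. The coefficients of $l$ lie in $(0,1)$. Every anti-nef cycle of the coset is effective, hence is $\ge l$, hence has the form $l'+D$ with $D\ge0$. By rationality,
$$\varphi(l'+D)=\varphi(l')+\varphi(D)-l'\cdot D\ge\varphi(l').$$
So $\varphi_{\min}=\varphi(l')$. The singularity is taut and weighted homogeneous, so both sides in Theorem 1.3 vanish. Thus $\varphi(l')=\varphi(l)$. ∎

Write $\sigma(M)$, $\iota(M)$ and $s(M)$ for the sums over the singular points of $M$.

**Proposition 2.2.** *Suppose $f$ is non-trivial, has no vanishing cycles, and $M$ has at most quotient singularities. Then:*

1. *$X$ is rational, weighted homogeneous and not Gorenstein, and $\sigma(X)=\sigma(M)$;*
2. *every singular point of $M$ is an RDP;*
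3. *$f$ is induced from a deformation of negative weight.*

*Proof.* By openness of versality, the germ of $\operatorname{Def}(X)$ at the point corresponding to $M$ is
$$\mathbb C^\lambda\times\prod_x\operatorname{Def}(M,x)$$
for some $\lambda$. Quotient singularities are taut, so near a general point the classifying arc of $f$ lies in the factor $\mathbb C^\lambda$. Hence $\lambda\ge1$.

Taking the Artin component in each $\operatorname{Def}(M,x)$ gives a smoothing component of $X$. Its Milnor fibre is diffeomorphic to the minimal resolution of $M$, so it is negative definite of rank $\mu=s(M)$. The formula $\mu_0+\mu_+=2p_g$ [St] shows that $X$ is rational. Noether's formula on a compactification of the smoothing [Lo] gives $\sigma(X)=\sigma(M)$.

By [W1, 3.13] and [Lo], this component has dimension $h^1(\Theta_V)+2\mu-2s$. Here
$$h^1(\Theta_V)=h^1(\Theta_V(-\log E))+\sum(b_i-1).$$
The Artin component of a quotient singularity has dimension $\sum(b_i-1)$. Therefore
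$$\lambda=h^1(\Theta_V(-\log E))+\iota(X)-\iota(M).\tag{2.2}$$
If $X$ were an RDP, then $M$ would have only RDPs, and (2.2) would give $\lambda=0$. So $X$ is not Gorenstein.

Let $N\subset V$ be the plumbing neighbourhood of $E$. Let $M^\circ$ be $M$ with conical neighbourhoods of its singular points removed. The manifold
$$W=N\cup_L(-M^\circ)$$
is negative definite, with $b_1=0$ and $b_2=s$. Its boundary is the union of the links $L_x$, with their usual orientations.

Consider the spin$^c$ structures with $c_1=K$ given by the complex structures. Twist the one on $N$ by $\mathcal O(l)$, where $l\in K+E+\Lambda$, and twist the one on $M^\circ$ by $K$. They agree on $L$, so they glue. By [OS1, Theorem 9.6], $c_1^2+s$ is at most four times the sum of the correction terms of the $L_x$. By [OS2, Corollary 1.5], four times the correction term of $L_x$ is the maximum of $c_1^2+b_2$ over the extensions to the resolution of $x$. With (2.1) this reads
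$$\sigma(X)-8\varphi(l)\le\sigma(M)-8\sum_x\varphi_{\min}(x).$$

Let $\kappa$ be the number of non-Gorenstein points of $M$. Lemma 2.1 now gives $\varphi_{\min}(X)\ge\kappa-\sigma(M)-\iota(M)$, and then
$$h^1(\mathcal O_V(-K-E))\le1-\kappa-\iota(X)+\iota(M).$$
By (2.2) and Theorem 1.3, $1\le\lambda\le1-\kappa$. So $\kappa=0$, $\lambda=1$, and equality holds in Theorem 1.3. This proves (1) and (2).

The Euler field of $\operatorname{Def}(X)$ lifts to the total space, so it is tangent to the factor $\mathbb C^\lambda$. As $\lambda=1$, the image of the classifying arc is an irreducible invariant curve through the origin. The weights occurring on such a curve are all positive, all zero, or all negative. Deformations of non-negative weight are equisingular [Pi], and $M$ has no point with the graph of $X$. This proves (3). ∎

In this situation Pinkham's construction [Pi] (see also [SSW, §8.1]) compactifies the general fibre to a projective surface $Z$. It contains an ample smooth rational curve $C$, and $Z-C$ is homeomorphic to the interior of $M$. Thus $b_1(Z)=0$ and $b_2(Z)=1$. The total space of the negative weight deformation is the cone over $(Z,C)$.

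**Corollary 2.3.** *Let $X$ be a quotient singularity and $f$ a non-trivial deformation with no vanishing cycles. Then $X=\frac1{dn^2}(1,dna-1)$ with $n\ge2$. If $d=1$, then $M$ is smooth. Otherwise $M$ has one singular point, of type $A_{d-1}$.*

*Proof.* Quotient singularities deform to quotient singularities, so Proposition 2.2 applies. Since $K_Z$ is $\mathbb Q$-linearly equivalent to a multiple of $C$, the deformation is $\mathbb Q$-Gorenstein. The RDPs of $M$ can be smoothed within the $\mathbb Q$-Gorenstein deformation space, so $X$ has the stated form by [KSB, 3.10].

Its $\mathbb Q$-Gorenstein deformations are $\{xy=P(z^n)\}/\mu_n$, with $P$ monic of degree $d$. Such a fibre is Gorenstein exactly when $P(0)\ne0$. Then $b_2+1$ is the number of distinct roots of $P$. Hence $P$ has a single root, which is non-zero. ∎

## 3. Restrictions on the graph

In Sections 3 and 4 we keep the hypotheses of Proposition 2.2. We assume in addition that $M$ is singular and that $X$ is not a quotient singularity.

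The graph $\Gamma$ of $X$ has a central $-b$ curve, with $b\ge2$, and $t\ge3$ arms with continued fractions $n_i/\omega_i$. Call an arm *short* if it has one vertex, that is, if $\omega_i=1$.

On the minimal resolution $\tilde Z$ of $Z$, the inverse image of $C$ is a star-shaped curve $D$. Its central curve $\tilde C$ has self-intersection $b-t$. Its arms are $n_i/q_i$, where $q_i=n_i-\omega_i$. A short arm of $\Gamma$ corresponds to an arm of $-2$ curves in $D$. Primes on $\omega_i$ and $q_i$ denote inverses modulo $n_i$. Put
$$e=C^2=b-\sum\frac{\omega_i}{n_i},\qquad\chi=(K_Z+C)\cdot C=t-2-\sum\frac1{n_i},\qquad\beta=\chi/e.$$
Then $\chi\ge0$ and $K_Z+C\equiv\beta C$. The divisor $-K_Z$ is ample exactly when
$$e-\chi=b-t+2-\sum\frac{\omega_i-1}{n_i}\tag{3.1}$$
is positive.

Write $K_V=-\sum m_vE_v$, so that all $m_v>0$. The log discrepancy $1-m_v$ equals $-\beta$ at the centre. At the $j$th vertex of an arm $n/\omega$ it equals $(-\beta u_j+w_j)/n$. Here $u_j$ and $w_j$ are the determinants of the parts of the arm after and before that vertex. It follows that
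$$m_v\text{ strictly decreases from the centre along each arm.}\tag{3.2}$$
Evaluating $(K+E)^2=\sigma+\iota-2$ with these values gives
$$\beta\chi+\sum\frac{\omega_i'}{n_i}=2-\sigma(X)-\iota(X).\tag{3.3}$$

**Lemma 3.1.** *$M$ has exactly one singular point $x$. If $g=|G_x|$, then $\chi\le1/g$ and $\beta\chi\le3/g$. If $-K_Z$ is ample, then $t=3$.*

*Proof.* One of $\pm K_Z$ is nef, so $0\le\operatorname{eu}(Z)=\operatorname{eu}(M)-\chi$ by (MY) and (KM). Two singular points in $M$ would force $\chi=0$. Then $-K_Z$ would be ample and $Z$ would have at least five singular points, contrary to (B). So $\operatorname{eu}(M)=1/g$. The remaining claims follow from (MY) for $(Z,C)$ and from (B). ∎

Let $R\subset\tilde Z$ be the exceptional curve of $x$, and $r$ its number of components. Then $\sigma(X)=r$.

**Proposition 3.2.** *One has $t=3$, and $-K_Z$ is ample. If $b=2$, then $\Gamma$ has two short arms.*

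The proof has two cases.

### 3.1. Type $A_r$ with $\chi>0$

Consider a lattice with orthogonal basis $\varepsilon_j$, where $\varepsilon_j^2=-1$, and put $c=\sum\varepsilon_j$. A class $v$ satisfies $v^2+c\cdot v=-2$ exactly when one of its coefficients is $1$ or $-2$ and all others are $0$ or $-1$. Call such a class *spherical*. If it has a coefficient $1$, call that index its *head*.

In [SSW], a tree with $s$ vertices is a *symplectic plumbing tree* if it embeds by spherical classes in such a lattice of rank $s$. The main theorem of [SSW] says that the minimal ones form seven families $\mathcal G,\mathcal W,\mathcal N,\mathcal M,\mathcal A,\mathcal B,\mathcal C$. From their definitions, a non-linear star-shaped member satisfies one of the following:

* $t=3$ and $b=4$ (family $\mathcal W$);
* $t=3$, $b=3$, and there is a short arm (family $\mathcal N$);
* $t\in\{3,4\}$, and there are $t-1$ short arms (families $\mathcal M,\mathcal A,\mathcal B,\mathcal C$).

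**Lemma 3.3.** *Suppose $x$ has type $A_r$. Then $\Gamma$ has a vertex $v$ with $m_v=1$ such that lowering its self-intersection by $r$ gives a symplectic plumbing tree.*

*Proof.* The manifold $\#^{r+1}\overline{\mathbb{CP}}{}^2$ is the union of the $A_r$ plumbing and a disk bundle over a sphere $S$ with $S^2=-(r+1)$. It has a characteristic class which vanishes on the plumbing and has degree $-(r+1)$ on $S$.

Cap off $W$ with this disk bundle. We get a closed negative definite manifold with $b_2=s+1$, and a characteristic class $c$ rationally equal to $K+S$. Since $K^2=r-s$, we have $c^2=-(s+1)$. By Donaldson's theorem the lattice is diagonal, and we may choose the basis so that $c=\varepsilon_0+\dots+\varepsilon_s$. From $c\cdot S=S^2$ we get $S=\varepsilon_0+\dots+\varepsilon_r$, after reordering.

Every vertex of $\Gamma$ is spherical, and so is every sum over a connected subgraph. Distinct vertices have distinct heads, since their product is non-negative. Let $v_j$ be the $j$th coefficient of $v$. The equation $c=K+S$ says
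$$\sum_vm_vv_j=\begin{cases}0,&j\le r,\\-1,&j>r.\end{cases}\tag{3.4}$$

Since $v\cdot S=0$, the part of $v$ with indices $\le r$ is either zero or of the form $\varepsilon_i-\varepsilon_j$. In the second case call $v$ *special*, and regard it as an arrow from $j$ to $i$. The arrows connect the indices $0,\dots,r$, because $\Gamma$ spans $S^\perp$ over $\mathbb Q$. By (3.4), each of these indices has an incoming and an outgoing arrow. Heads are distinct, so the arrows form one cycle of length $r+1$.

By (3.4) again, all special vertices have the same value $m_v=m$. By (3.2), they lie on different arms.

*Claim: some index $j>r$ occurs in just one vertex, with coefficient $-1$.*

Suppose not. There are $s+1$ indices and $s$ vertices, so some index is not a head. Any such index exceeds $r$ and occurs in some vertex, by (3.4). It therefore has coefficient $-2$ in the spherical class $\sum_{v\in\Gamma}v$. Consequently there is only one such index, and every vertex has a head. Moreover, every index has coefficient $-1$ in at most two vertices.

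Delete the special vertices, and let $P$ be the sum over the component containing the centre. Then $P\cdot v=1$ for each special $v$. So $P$ has a head $a$, and $a$ has coefficient $-1$ in every special vertex. Hence $r=1$.

Call the special vertices $v$ and $v'$. Since $v\cdot v'=0$, exactly two indices have coefficient $-1$ in both: $a$ and one other, $a'$. Neither occurs negatively in any other vertex. As $P$ has only one positive coefficient, $a'$ is not the head of a vertex of $P$.

The sum over the path strictly between $v$ and $v'$ also has product $1$ with both, so its head is $a$. Thus $a$ is the head of a vertex $u$ on this path. By (3.4) and (3.2),
$$2m-1=m_u>m.$$
If $a'$ is not a head, then (3.4) gives $2m=1$, which is impossible. If it is the head of $u'$, then $m_{u'}=2m-1>m$. But $u'$ lies beyond $v$ or $v'$, contrary to (3.2). This proves the claim.

The vertex containing the index $j$ has $m_v=1$, by (3.4). In that vertex replace $-\varepsilon_j$ by $-S$. The class stays spherical, its square drops by $r$, and its products with the other vertices are unchanged. The new tree lies in the span of $s$ basis vectors. ∎

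When $\chi>0$ the centre has $m_v=1+\beta>1$, so it is not the modified vertex. Hence $\Gamma$ itself satisfies one of the three conditions listed above. Rationality gives $b\ge t-1$, so (3.1) is positive in each case. With Lemma 3.1, this proves Proposition 3.2 in the present case.

### 3.2. Types $D$ and $E$, and the case $\chi=0$

Here $\chi\le1/8$ and $\beta\chi\le3/8$. If $t\ge4$, then $\chi=0$ or $\chi\ge1/6$, and the first is excluded by Lemma 3.1. So $t=3$, and $(n_1,n_2,n_3)$ is one of
$$(2,3,n)\ \ (6\le n\le24),\qquad(2,4,n)\ \ (4\le n\le8),\qquad(2,5,5),\quad(3,3,3),\quad(3,3,4).$$

If $b\ge3$, then $e\ge\sum1/n_i=1-\chi>\chi$, and we are done. So let $b=2$. By (3.1) it suffices to show that the first two arms are short.

The left side of (3.3) is a positive integer $J\le3/8+2+\chi<3$. If $J=1$, then $\sum\omega_i'/n_i\le1$. For each listed triple this forces $\omega_1'=\omega_2'=1$, as required.

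Suppose $J=2$ and the first two arms are not both short. Then $r=-\iota(X)$, and (3.3) becomes
$$\chi^2=\Big(\sum\frac{q_i}{n_i}-1\Big)\Big(\sum\frac{q_i'}{n_i}-1\Big),\tag{3.5}$$
where the first factor is $e>0$.

* If $\chi=0$, then all $q_i'=1$, so $e=0$.
* For $(2,5,5)$, equation (3.5) requires $q_2+q_3=q_2'+q_3'=3$.
* For $(3,3,4)$, it requires $4(q_1+q_2)+3q_3=13$.

All three are impossible. There remain $(2,3,n)$ and $(2,4,n)$ with $q_2=1$. Put $h=6$ or $h=4$ respectively, $q=q_3$, and $qq'=1+nw$. Then $\chi=1/h-1/n$ and $e=q/n-1/h$. Equation (3.5) is equivalent to
$$q+q'=hw+2.$$
We have $w\neq0$, since $e>0$.

If $w=1$, the third arm of $D$ is $[q',q]$. The sums $\sum(b_i-3)$ over two dual arms add up to $-2$. This gives $r=-\iota(X)=8$ for $h=6$, and $r=7$ for $h=4$. So $g\ge20$. But $n\ge2h-1$, so $\chi>1/20$, contrary to Lemma 3.1.

If $w\ge2$, write $w=\delta k^2$ with $\delta$ squarefree. The numbers $q-1$ and $q'-1$ have sum $hw$ and product $(n-h)w$, so $w$ divides their squares. Write them as $\delta k\alpha$ and $\delta k\alpha'$. Then
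$$\alpha+\alpha'=hk,\qquad n-h=\delta\alpha\alpha'\ge2h-2,\qquad hq-n=\delta\alpha^2.$$
So $h=6$ and $n\ge16$. Then $\chi>1/12$, and $x$ has type $D_4$.

The curves of $D$ and $R$ span a sublattice of finite index in a unimodular lattice, and their discriminants are $6q-n$ and $4$. So $6q-n$ is a square, which gives $\delta=1$ and $k\ge2$. Now $\alpha\alpha'\le18$ forces $\{\alpha,\alpha'\}=\{1,6k-1\}$. Then
$$\max(q,q')=1+k(6k-1)>6k+5=n,$$
a contradiction. This completes the proof of Proposition 3.2. ∎

## 4. Rulings and $-1$ curves

Write $-K_{\tilde Z}\equiv\sum c_iD_i$. Since $K_Z\equiv-(1-\beta)C$ with $\beta<1$, all $c_i$ are positive. Since $(Z,C)$ is purely log terminal and $K_Z+C\equiv\beta C$ with $\beta\ge0$, we have $c_i<1$ for $D_i\ne\tilde C$.

We shall rule the surface with one fibre $F_\infty$ supported on $D$ and containing $\tilde C$. Call a component of a reducible fibre *extra* if it is not in $D\cup R$. An extra curve meets $D$, because $C$ is ample, and it misses $\tilde C$. As in [W3], adjunction and the bounds on the $c_i$ show:
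$$\text{every extra curve }\ell\text{ is a }-1\text{ curve with }\ell\cdot D\ge2.\tag{4.1}$$

A $-1$ curve in a fibre meets at most two other components, and its multiplicity is the sum of theirs. If it has multiplicity one, the fibre contains a second $-1$ curve.

The curve $R$ lies in a fibre $F_0$, and its neighbours there are extra. Suppose they all have multiplicity one. Then they are ends of $F_0$, and there are exactly two of them since $K\cdot F_0=-2$. Blowing down from one end shows that $F_0$ is a chain
$$F_0=\ell_0+R+\ell_0'.\tag{4.2}$$
In this case $F_0\cdot D\ge4$, by (4.1).

### 4.1. The case $b\ge3$ does not occur

Blow up $b-3$ times the point where $\tilde C$ meets its first arm, and include the new curves in $D$. Now $F_\infty=\tilde C$ has square zero, and the horizontal part of $D$ consists of three sections.

The coefficients of $-K$ on the new curves are non-increasing and less than $1$. The coefficients on the three sections add up to $-K\cdot\tilde C=2$, so the last new coefficient is positive. Hence (4.1) still holds.

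A neighbour of $R$ of multiplicity at least two would meet no section and at most one vertical curve of $D$, contrary to (4.1). So $F_0$ has the form (4.2). This is impossible, since $F_0\cdot D=3$.

### 4.2. The case $b=2$

Now $\tilde C^2=-1$. Two arms of $D$ consist of $-2$ curves, say $P_1,\dots,P_u$ and $B_1,\dots,B_v$ with $u\ge v$. Since $\chi\ge0$, we have $u\ge2$. Write the third arm as $Q,T_1,\dots,T_k$, with $k\ge0$.

Use the ruling with
$$F_\infty=P_1+2\tilde C+B_1.$$
The horizontal curves of $D$ are the bisection $Q$, the section $P_2$, and, if $v\ge2$, the section $B_2$. Let $\nu(F)\ge1$ be the number of extra curves in a reducible fibre $F\ne F_\infty$. The curves of $D\cup R$ form a rational basis of the Picard group, so
$$\sum_F(\nu(F)-1)=\begin{cases}1,&v=1,\\2,&v\ge2.\end{cases}\tag{4.3}$$
If $\nu(F)=1$, the extra curve meets no section. So $F$ contains $P_3$, and also $B_3$ if $v\ge2$.

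Contract all fibre components disjoint from $P_2$. The result is the Hirzebruch surface $\mathbb F_2$, with negative section $P_2$. The image $\bar Q$ of $Q$ misses $P_2$, and it is smooth and ramified over $\infty$. So in affine coordinates it is a cubic $\eta^2=\psi(\xi)$, and $\bar Q^2=8$. Being rational, it has one singular point, a node or a cusp.

If $v\ge2$, the image $\bar B$ of $B_2$ misses $P_2$ and passes through the point of $\bar Q$ over $\infty$. So it is a non-vertical line in the $(\xi,\eta)$-plane, and $\bar B^2=2$. It is blown up once over $\infty$, and hence three times in the affine plane.

There are two possibilities for $F_0$.

**Case I: a neighbour $\ell$ of $R$ has multiplicity at least two.** By (4.1), $\ell$ meets $Q$ and a vertical curve of $D$, and it has multiplicity two. That vertical curve is not one of the $T_i$, since $Q$ meets $F_0$ only in $\ell$. So it is a $-2$ curve, and $F_0$ is a chain $[2,1,2]$. Every section in $D$ must meet this vertical curve. Hence
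$$F_0=P_3+2\ell+R,\qquad(u,v,r)=(3,1,1).$$
In this fibre $\bar Q$ is smooth and ramified.

**Case II: $F_0$ has the form (4.2).** Then $v\ge2$ and $\ell_0\cdot D=\ell_0'\cdot D=2$. Say $\ell_0$ meets $P_2$. If $\ell_0'\cdot Q=2$, then $\bar Q$ would have two infinitely near double points, which is impossible. So $\ell_0'$ meets both $Q$ and $B_2$.

Thus $\bar B$ has contact of order $r+1$ with $\bar Q$ at a smooth point. It follows that $r\le2$ and that $\bar B$ misses the singular point of $\bar Q$. The three affine blow-ups on $\bar B$ are exactly those which separate it from $\bar Q$.

**The remaining fibres.** Let $F_1$ be the fibre over the singular point of $\bar Q$, and $\ell_1$ its component meeting $P_2$. This component is extra: in Case I because $P_3\subset F_0$, and in Case II because it meets both $P_2$ and $B_2$. So $\nu(F_1)\ge2$. By (4.3), $\nu(F_1)=2$, and any further reducible fibre has $\nu=1$.

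In Case I there is no further reducible fibre, since $P_3\subset F_0$. In Case II a further reducible fibre contains $P_3$ and $B_3$, so it contains a blown-up point of $\bar B$. There are two subcases.

* **II(a): $r=2$.** There is no further reducible fibre, $u=v=2$, and $\bar B$ is a flex tangent.
* **II(b): $r=1$.** There is one further reducible fibre $F_2$, through the remaining point of $\bar B\cap\bar Q$. Its original component is $P_3$, and its first exceptional curve is $B_3$. These are disjoint $-2$ curves, so $F_2=P_3+2\ell+B_3$. Thus $u=v=3$, and $\bar Q$ is smooth and ramified in this fibre.

A cuspidal cubic $\eta^2=\xi^3$ has neither a smooth affine ramification point nor an affine flex. So $\bar Q$ is nodal in every case.

It remains to describe $F_1$. It consists of $\ell_1$, the curves $T_i$, and one more extra curve $\ell_2$. If $k=0$, the node is blown up once.

If $k>0$, then (4.1) shows that one branch of $Q$ meets $\ell_2$, while the other meets $T_1$. So $\ell_2$ has multiplicity one. From $K\cdot F_1=-2$, all the $T_i$ are $-2$ curves, and $F_1$ is a chain with ends $\ell_1$ and $\ell_2$. Thus $F_1$ arises by blowing up the node, and then blowing up $k$ more times along one branch.

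Let $j$ be the number of blow-ups on $\bar Q$ outside $F_\infty$ and $F_1$. Then $Q^2=8-2-4-k-j$, and this must be at most $-2$. The arm dual to $[d,2^k]$ is $[2^{d-2},k+2]$. We obtain the following list.

| Case | $j$ | Arms of $D$ | $X$ | $x$ |
|---|---|---|---|---|
| I | 2 | $[2],\ [2^3],\ [k,2^k]$ | $\mathcal T(2,4,4;k-2)$ | $A_1$ |
| II(a) | 3 | $[2^2],\ [2^2],\ [k+1,2^k]$ | $\mathcal T(3,3,3;k-1)$ | $A_2$ |
| II(b) | 4 | $[2^3],\ [2^3],\ [k+2,2^k]$ | $\mathcal T(4,4,2;k)$ | $A_1$ |

### 4.3. Existence

Take the cubic $\eta^2=\xi(\xi-1)^2$. Its smooth locus is the group $\mathbb C^*$, with origin at infinity, and $(0,0)$ is the point of order two.

* For Case I, take $F_0$ over $\xi=0$.
* For Case II(a), take $\bar B$ to be the tangent at a point of order three.
* For Case II(b), take $\bar B$ to be the tangent at a point of order four. It passes through $(0,0)$.

Perform the blow-ups described above, and contract $R$ and the arms of $D$. Counting curves shows that the resulting rational surface $Z$ has Picard number one. Hence $Z-C$ is rationally acyclic, and it has one singular point, of the stated type. By (3.1), $-K_Z$ is ample.

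Kawamata–Viehweg vanishing gives $H^1(Z,\mathcal O(iC))=0$ for $i\ge0$. Let $\mathcal R=\bigoplus_{i\ge0}H^0(Z,\mathcal O(iC))$, and let $\tau\in\mathcal R_1$ define $C$. By the vanishing, $\mathcal R/\tau\mathcal R$ is the section ring of the $\mathbb Q$-divisor $C|_C$. This is the graded ring of the singularity in the table [Pi]. So $\tau:\operatorname{Spec}\mathcal R\to\mathbb C$ is a deformation of that singularity, with general fibre $Z-C$.

## 5. Fibres with a non-quotient singularity

**Proposition 5.1.** *If $f$ has no vanishing cycles and $M$ has a non-quotient singularity, then $f$ preserves the graph.*

We consider projective birational maps $\pi:\mathcal Y\to\mathcal X$ which are isomorphisms over the smooth locus of $f$, with $\mathcal Y$ normal and $\mathbb Q$-factorial. We require the special fibre to be reduced,
$$\mathcal Y_0=Y+Z_1+\dots+Z_m,$$
where $Y$ is the strict transform of $X$ and the $Z_i$ are normal.

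Let $\mathcal H$ be the reduced sum of the horizontal exceptional divisors. Write $Y_\tau$ and $H_\tau$ for the general fibres of $\mathcal Y$ and $\mathcal H$. Since $M$ is rationally acyclic,
$$H^*(Y_\tau;\mathbb Q)\cong H^*(H_\tau;\mathbb Q).\tag{5.1}$$

**Lemma 5.2.** *Every curve in $\pi^{-1}(0)$ lies in an exceptional divisor. If $m=0$, then $H^2(\pi^{-1}(0);\mathbb Q)\to H^2(Y_\tau;\mathbb Q)$ is injective.*

*Proof.* Let $c\in H^2(\mathcal Y;\mathbb Q)=H^2(\pi^{-1}(0);\mathbb Q)$ restrict to zero on $Y_\tau$. On a resolution of $Y$, the class $c$ is a rational combination of exceptional curves, so it vanishes on $L$. It therefore lifts to cohomology relative to the boundary of the family. The special and general fibres are homologous relative to that boundary, so
$$(c|_Y)^2+\sum(c|_{Z_i})^2=0.\tag{5.2}$$
The first term is negative unless $c$ vanishes on every exceptional curve of $Y$. This proves the second assertion.

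Now let $A$ be $\pi$-ample. By (5.1), we can subtract a horizontal exceptional $\mathbb Q$-divisor from $A$ to get a class vanishing on $Y_\tau$. The matrix $(Z_i\cdot Z_j\cdot A)$ is negative definite. So we can then add multiples of the $Z_i$ to get a class $c$ with $c\cdot Z_i\cdot A=0$ for all $i$.

By the Hodge index theorem and (5.2), $c$ is numerically trivial. Thus $A$ is numerically equivalent to an exceptional divisor, whose negative is effective by the negativity lemma. Every contracted curve lies in the support of that divisor. ∎

### 5.1. Removing the vertical divisors

Make a semistable reduction, with all exceptional divisors in the boundary, and run the threefold minimal model program over $\mathcal X$ [KM, Ch. 7]. We get a model as above for which $(\mathcal Y,\mathcal Y_0+\mathcal H)$ is dlt and $K+\mathcal Y_0+\mathcal H$ is $\pi$-nef.

By the negativity lemma, $Y_\tau-H_\tau$ is $M$ with its non-quotient points removed. There is at least one such point, so
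$$\operatorname{eu}(Y_\tau-H_\tau)\le0.\tag{5.3}$$

Adjunction gives dlt pairs $(Z_i,\Delta_i)$, with $\Delta_i$ reduced and $K_{Z_i}+\Delta_i$ nef. We compute the left side of (5.3) by specialization. It is the integral over $\mathcal Y_0$, with respect to Euler characteristic, of the function $y\mapsto\operatorname{eu}(M_y-H_\tau)$. Here $M_y$ is the local Milnor fibre of $\mathcal Y$ at $y$. By Lemma 5.2 there are three kinds of points.

*Points of $X-\{0\}$.* These contribute $\chi_{\rm top}(L)=0$ in total.

*Points on at least two components of $\mathcal Y_0+\mathcal H$.* Locally the pair is a cyclic quotient of $\mathbb C^3$ with coordinate planes [K+, 16.15]. So $M_y-H_\tau$ is a finite quotient of a product with a circle factor, and it contributes zero.

*Points $y\in Z_i-\Delta_i$.* Here $Z_i$ has at most a quotient singularity. The fibre $M_y$ is Stein, has quotient singularities, and is bounded by a rational homology sphere. So $H_1(M_y;\mathbb Q)=0$, and the intersection form on $H_2(M_y;\mathbb Q)$ is non-degenerate. Its classes are orthogonal to the curves of $H_\tau$, so they vanish in $H_2(Y_\tau;\mathbb Q)$ by (5.1). Thus $M_y$ is rationally acyclic, and Corollary 2.3 gives $\operatorname{eu}(M_y)\ge1/|G_y|$.

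Combining these with (MY), we find
$$0\ge\sum\operatorname{eu}(Z_i-\Delta_i)\ge\tfrac13\sum(K_{Z_i}+\Delta_i)^2.$$
So no $K_{Z_i}+\Delta_i$ is big. By log abundance [KMM] the relative log canonical model exists, and every $Z_i$ is contracted on it.

Take a $\mathbb Q$-factorial dlt modification of this model with its horizontal boundary. It extracts no vertical divisor, since the pair stays log canonical when the special fibre is added. After renaming, we have a model with $m=0$ for which $(\mathcal Y,\mathcal H)$ is dlt and $(\mathcal Y,Y+\mathcal H)$ is log canonical.

### 5.2. Local triviality

Put $F=\pi^{-1}(0)$ and $H_0=\mathcal H\cap Y\subset F$. By log canonicity, $Y$ is smooth and $H_0$ is reduced at the generic points of $H_0$. So $H_0$ has at least as many components as $H_\tau$. By Lemma 5.2 and (5.1),
$$b_2(F)\le b_2(H_\tau)\le b_2(H_0)\le b_2(F).$$
Hence $F=H_0$, and the injection of Lemma 5.2 is an isomorphism.

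Since $\mathcal Y$ is klt, both $\mathcal Y$ and $\mathcal H$ are Cohen–Macaulay [KM, 5.25]. So $Y$ is normal and $H_0$ is reduced. The pair $(Y,H_0)$ is log canonical and $H_0$ is $\mathbb Q$-Cartier. Therefore $H_0$ is nodal, and $Y$ has only quotient singularities, all lying on $H_0$.

As before, $H^1(M_y;\mathbb Q)=0$ for every $y\in F$. The vanishing cycle sequence now shows that every $M_y$ is rationally acyclic, and that $H_0$ and $H_\tau$ have the same Betti numbers. So no node of $H_0$ is smoothed, and each $H_\tau\cap M_y$ is contractible.

Consider a connected finite cover of the germ $(\mathcal Y,y)$, étale outside the singular points of the fibres. The inverse image of $\mathcal H$ is Cohen–Macaulay, with reduced special fibre. So its Milnor fibre is connected. If the cover has degree greater than one, it must therefore ramify over $H_\tau\cap M_y$.

Suppose the deformation of $(Y,y)$ were non-trivial. By Corollary 2.3, its index one cover would have degree greater than one and be étale over $M_y$. This is impossible. Hence locally $\mathcal Y=(\mathbb C^2/G)\times\mathbb C$.

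If $G=1$, the family of curves $H_\tau$ is locally trivial, because no node is smoothed. If $G\ne1$, the cover $\mathbb C^2\times\mathbb C$ shows that $H_\tau$ passes through the singular point. The inverse image of $H_\tau\cap M_y$ then has Euler characteristic $1$. At $\tau=0$ this inverse image is smooth or nodal. In the nodal case the node therefore persists, and it lies at the origin by $G$-invariance.

So $(\mathcal Y,\mathcal H)$ is a locally trivial family of pairs. Resolving it simultaneously gives good resolutions of $X$ and of $M$ with the same weighted graph. This graph is connected, so $M$ has one singular point. This proves Proposition 5.1. ∎

## 6. Conclusion

*Proof of the Main Theorem.* A trivial deformation preserves the graph. So does one whose fibre has a non-quotient singularity, by Proposition 5.1. In all other cases Proposition 2.2 applies. If $M$ is smooth, we are in case (2). If $M$ is singular and $X$ is a quotient singularity, Corollary 2.3 gives (3). Otherwise Sections 3 and 4 give (4) or (5). Existence was shown in the Introduction and in §4.3. ∎

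*Proof of Corollary 1.2.* Only the assertion about integral homology remains. In cases (2)–(5), $M$ is Gorenstein, while $X$ is rational and not Gorenstein. So $c_1(K_M)$ is non-zero on $L$, and $H^2(M;\mathbb Z)\ne0$. ∎

The vanishing cycle sequence gives a global form of the theorem.

**Corollary 6.1.** *Let $S_\tau$ be a flat proper family of normal surfaces over a disk, and suppose $H^*(S_0;\mathbb Q)\to H^*(S_\tau;\mathbb Q)$ is an isomorphism. Then distinct singular points of $S_\tau$ have distinct limits. A singular point not of type $A$ keeps its resolution graph in the limit. Every change of graph is one of those in cases (2)–(5) of the Main Theorem.*
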